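\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\a{\alpha}
\def\g{\gamma}
\def\G{\Gamma}
\def\Sg{\Sigma}
\def\Af{\mathbb A}
\def\CC{\mathbb C}
\def\FF{\mathbb F}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\cb{\mathcal B}
\def\ch{\mathcal H}
\def\co{\mathcal O}
\def\Fl{\mathcal Fl}
\def\fm{\mathfrak m}
\def\perf{{\rm perf}}
\def\pt{{}^{\rm p}\tau}
\def\pH{{}^{\rm p}\!H}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Local cohomology of Springer fibers]{Local cohomology and perfect Cohen-Macaulayness of Springer fibers}
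\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Springer fiber, local cohomology, Cohen-Macaulay, perverse sheaf}
\subjclass[2020]{14M15, 17B08, 14B15}

\begin{abstract}
We prove that Springer fibers, in every type and every characteristic, are cohomological complete intersections. In positive characteristic, their perfections are Cohen-Macaulay.
\end{abstract}

\maketitle

\section*{Introduction}

Springer fibers are the fixed point varieties, in the flag variety, of elements of a reductive group or of its Lie algebra. Their cohomology carries the Springer representations of the Weyl group \cite{Spr} and is well understood (see De Concini, Lusztig and Procesi \cite{DLP}). Much less is known about their singularities.

The first reducible example is the fiber of a subregular nilpotent element of $\mathfrak{sl}_n$, which is a chain of $n-1$ projective lines. In general, Tits showed that any two points in the fiber of a unipotent element are joined by a chain of lines (see \cite[\S 3.9]{St}). Spaltenstein \cite{Sp} used these lines to prove that the fiber is equidimensional.

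Later work on singularities deals mostly with one irreducible component at a time. In type $A$, the components are smooth for Jordan types of hook or two-row shape (see Fung \cite{Fu}). Fresse and Melnikov \cite{FM} showed that apart from these, the types $(a, b, 1)$ and the type $(2,2,2)$, there is always a singular component. Perrin and Smirnov \cite{PS} proved that for elements of square zero in types $A$ and $D$, the components are normal and have rational singularities.

This leaves open a basic question about the way the components fit together: is the whole Springer fiber Cohen-Macaulay? Counting equations does not help. A fiber of dimension $d$ in a flag variety of dimension $N$ is locally given by $N$ equations, which is $d$ too many. To our knowledge, it was not even known in general whether the components through a given point are connected in codimension one.

In this paper we answer the question up to perfection, for all Springer fibers. We show that the local cohomology of the flag variety with support in a Springer fiber is concentrated in a single degree, as it would be for a complete intersection. In characteristic $p$, this says exactly that the perfection of the fiber is Cohen-Macaulay. We also prove the topological counterpart: the constant sheaf $\FF_\ell[d]$ is perverse. See Theorem \ref{main}. Local connectedness in codimension one follows, and so does a Lefschetz theorem for arbitrary hyperplane sections. For the reduced scheme structure itself, we obtain Cohen-Macaulayness at the $F$-injective and the Du Bois points. We do not decide whether it holds at all points.

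Let us describe the argument. Let $\cb_x$ be a Springer fiber and $s$ a simple reflection. The flag variety is a $\PP^1$-bundle $\pi_s: G/B \to G/P_s$. Let $Y_s$ be the fixed point variety of $x$ in $G/P_s$. We have the diagram
\[\xymatrix{\cb_x \ar@{^{(}->}[rr] \ar[rd] & & \pi_s^{-1}(Y_s) \ar[ld] \\ & Y_s &}\]
and $\cb_x$ is locally cut out in $\pi_s^{-1}(Y_s)$ by one equation. He \cite{He} also treats a reducible fiber in one piece, as a hypersurface in an auxiliary space, in the setting of local models. There the auxiliary space is known to be Cohen-Macaulay. Here $Y_s$ need not even be equidimensional, so no single $s$ gives the result.

Instead we play the different $s$ against each other. We truncate the local cohomology complex of $\cb_x$, keeping only the degrees that ought to vanish, and let $\Sg$ be the set of points at which the derived fiber of this truncation is nonzero. This is its support in the sense of Foxby \cite{Fo}. Unlike the usual support, it is compatible with pullback. The key step, Proposition \ref{key}, is that the truncation comes from $Y_s$, whatever the singularities of $Y_s$ may be. So $\Sg$ is a union of fibers of $\cb_x \to Y_s$, for every $s$. By Tits' argument, $\Sg$ is then either empty or everything. It misses a generic point, so it is empty.

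Propagating a property along these fibers is the method of Spaltenstein \cite{Sp} and of Kazhdan and Lusztig \cite{KL}, who applied it to the dimension of components. The truncation that we use on $Y_s$ is a tilt in the sense of Happel, Reiten and Smal\o\ \cite{HRS}. Tilts were used for maps with one-dimensional fibers by Bridgeland \cite{Br}.

The same proof covers the exotic Springer fibers of Kato \cite{Ka}. It also covers affine Springer fibers in the affine flag variety, in equal and in mixed characteristic (Theorem \ref{aff}). On the other hand, the theorem is false for Spaltenstein varieties in partial flag varieties.

Finally, the result can be read as a statement on matrices. For any integers $r_1, r_2, \ldots$, the variety of strictly upper triangular $n \times n$-matrices $X$ with
$${\rm rank}(X)=r_1, \quad {\rm rank}(X^2)=r_2, \quad {\rm rank}(X^3)=r_3, \quad \ldots$$
is either empty or a cohomological complete intersection.

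\section{Springer fibers}

\subsection{}\label{setup} Let $k$ be an algebraically closed field of characteristic $p \ge 0$ and $\ell$ a prime different from $p$. Let $G$ be a connected reductive group over $k$, $B$ a Borel subgroup and $T \subset B$ a maximal torus. Let $W$ be the Weyl group and $S$ the set of simple reflections. For $s \in S$, we write $\a_s$ for the simple root and $P_s \supset B$ for the parabolic subgroup $B \cup B s B$.

We consider a $G$-variety $V$ with a $B$-stable closed subvariety $V^+$, of one of the following two kinds.

(i) $V=G$ with the conjugation action, and $V^+=B$.

(ii) $V$ is a finite dimensional representation, every weight of $V$ is a rational multiple of a root or is zero, and $\sum_{c>0} \dim V_{c \a} \le 1$ for every root $\a$. Here $V^+$ is the sum of $V_0$ and of the weight spaces $V_{c \a}$ with $c>0$ and $\a>0$.

For $x \in V$, the {\it Springer fiber} of $x$ is the reduced closed subscheme
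$$\cb_x=\{g B \in G/B;\ g^{-1} \cdot x \in V^+\}.$$
Case (i), and case (ii) with $V=\Lie G$, give the usual Springer fibers. Other examples of (ii) are $(\Lie G)^*$ and the representation $k^{2n} \oplus \wedge^2 k^{2n}$ of $Sp_{2n}$. The latter gives the exotic Springer fibers.

\subsection{} For a closed subset $Z$ of a noetherian scheme $A$, we denote by $\G_Z$ the functor that takes the subsheaf of sections supported on $Z$, and by $\ch^j_Z$ the cohomology sheaves of $R \G_Z$.

Let $Z$ be a scheme locally of finite type over $k$, of pure dimension $d$. Following Hellus and Schenzel \cite{HS}, we call $Z$ a {\it cohomological complete intersection} if
$$\ch^j_U(\co_A)=0 \quad \text{ for } j \neq n-d$$
whenever an open subscheme $U$ of $Z$ is embedded as a closed subscheme in a smooth $k$-scheme $A$ of pure dimension $n$.

Suppose that $p>0$. For a ring $R$ over $k$, let $R_\perf$ be the direct limit of $R$ along the Frobenius map. We say that {\it the perfection of $Z$ is Cohen-Macaulay} if $H^i_\fm(R_\perf)=0$ for every local ring $(R, \fm)$ of $Z$ and every $i<\dim R$.

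Our main result is the following.

\begin{thm}\label{main}
Let $x \in V$ with $\cb_x \neq \emptyset$ and let $d=\dim \cb_x$. Then $\cb_x$ is of pure dimension $d$ and

(1) $\cb_x$ is a cohomological complete intersection.

(2) If $p>0$, the perfection of $\cb_x$ is Cohen-Macaulay.

(3) The complex $\FF_\ell[d]$ on $\cb_x$ is perverse.
\end{thm}

\begin{cor}\label{cons}
Keep the notation of Theorem \ref{main} and let $R$ be a local ring of $\cb_x$.

(1) Any two irreducible components of $\Spec \hat R$ can be joined by a sequence of components in which consecutive terms meet in codimension one.

(2) If $p>0$ and $R$ is $F$-injective, or if $k=\CC$ and $R$ is Du Bois, then $R$ is Cohen-Macaulay.

(3) Let $H \subset \cb_x$ be a closed subset with affine complement, for instance any hyperplane section. Then $H^i(\cb_x, \FF_\ell) \to H^i(H, \FF_\ell)$ is bijective for $i<d-1$ and injective for $i=d-1$. If $k=\CC$, the same holds for singular cohomology with coefficients in $\ZZ$.

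(4) The variety of strictly upper triangular matrices of any given Jordan type is a cohomological complete intersection.
\end{cor}

\begin{rmk}
Complete flags are essential. Let $x$ be a nilpotent endomorphism of $k^4$ of rank one. The Spaltenstein variety of flags $V_1 \subset V_3$ with $x k^4 \subset V_3$, $x V_3 \subset V_1$ and $x V_1=0$ is the union of the two projective planes $\{V_1={\rm im}\, x\}$ and $\{V_3=\ker x\}$. They meet in a single point, so Corollary \ref{cons} (1) fails for this variety.
\end{rmk}

\subsection{}\label{affsetup} Let $F$ be $k((\varpi))$ or, if $p>0$, a finite extension of the fraction field of the Witt vectors of $k$. Regard $G$ as a split group over $F$. Let $I$ be an Iwahori subgroup and $\Fl=LG/I$ the affine flag variety. It is an increasing union of projective $k$-schemes, or of perfections of such in mixed characteristic (\cite{Zh}, \cite{BS}). For $\g \in G(F)$, let $\Fl_\g$ be the reduced locus of the points $g I$ with $g^{-1} \cdot \g \in I$. For $\g \in (\Lie G)(F)$, we use $\Lie I$ in place of $I$.

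We say that $\Fl_\g$ is {\it locally bounded} if each of its points has a neighborhood in $\Fl_\g$ that lies in a finite union of Schubert varieties. This is the finiteness property of regular semisimple elements proved in \cite{KL}; see Chi \cite{Ch} for mixed characteristic.

\begin{thm}\label{aff}
If $\Fl_\g$ is nonempty and locally bounded, then it is of some pure dimension $d$ and satisfies (1), (2) and (3) of Theorem \ref{main}.
\end{thm}

In mixed characteristic, (1) and (2) refer to any scheme of finite type whose perfection is open in $\Fl_\g$. In equal characteristic and for $p$ not too small, affine Springer fibers can also be studied globally, through Hitchin fibers \cite{Ng}. Our proof is local and makes no assumption on $p$.

\section{Supports of truncations}

\subsection{}\label{supp} Let $A$ be a noetherian scheme and $K$ a bounded complex on $A$ with quasi-coherent cohomology. Set
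$$\supp K=\{a \in A;\ K \otimes^L \kappa(a) \neq 0\}.$$
Here $a$ runs over all points of $A$, closed or not, and $\kappa(a)$ is the residue field. We need three facts.

(a) $K=0$ if and only if $\supp K=\emptyset$.

(b) $\supp f^* K=f^{-1}(\supp K)$ for a flat morphism $f$.

(c) $\supp R \G_Z K=Z \cap \supp K$ for a closed subset $Z$.

Fact (a) is \cite[Lemma 2.6]{Fo} and (b) is immediate. For (c), note that $R \G_Z$ is locally the tensor product with the complexes $[\co_A \to \co_A[1/g_i]]$, where the $g_i$ are equations of $Z$. The same description shows that $R \G_Z$ commutes with flat pullback and that $R \G_Z R \G_{Z'}=R \G_{Z \cap Z'}$.

\subsection{} Let $A$ be a smooth $k$-scheme of finite type and pure dimension $n$, and let $Z \subset A$ be closed. For $m \in \ZZ$, set
$$\Sg_m(Z, A)=\supp \bigl(\tau_{>n-m} R \G_Z \co_A \bigr) \subset Z.$$
This is compatible with restriction to open subsets of $A$.

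\begin{lem}\label{ci}
Let $f: A' \to A$ be a smooth morphism of relative dimension $r$. Let $D \subset A'$ be the zero set of $t$ functions and $Z'=D \cap f^{-1}(Z)$. Suppose that the fibers of $Z' \to Z$ have dimension at most $r-t$. Then
$$\Sg_{m+r-t}(Z', A')=Z' \cap f^{-1} \Sg_m(Z, A).$$
\end{lem}

Proof. After shrinking $A'$ around $Z'$, all fibers of $D \to A$ have dimension at most $r-t$. At each point of $D$, the $t$ functions then form a regular sequence on the fiber of $f$. By \cite[Corollary to Theorem 22.5]{Ma}, they form a regular sequence on $\co_{A'}$ whose successive quotients are flat over $A$. Hence they act as a regular sequence on $f^* M$ for any coherent sheaf $M$ on $A$, and $\ch^j_D(f^* M)=0$ for $j \neq t$. By passing to direct limits, this holds for quasi-coherent $M$ as well.

So the functor $R \G_D f^*[t]$ commutes with truncation. Since $R \G_{Z'} \co_{A'}=R \G_D f^* R \G_Z \co_A$, we get
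$$\tau_{>n-m+t} R \G_{Z'} \co_{A'}=R \G_D f^* \tau_{>n-m} R \G_Z \co_A.$$
Now apply $\S$\ref{supp} (b) and (c). \qed

\begin{cor}\label{intr}
(1) For a closed subscheme $Z$ of $A$, the set $\Sg_m(Z, A)$ depends only on $Z$. Thus $\Sg_m(Z)=\Sg_m(Z_{\rm red})$ is defined for any scheme $Z$ locally of finite type over $k$.

(2) If $h: Z' \to Z$ is smooth of relative dimension $e$, then $\Sg_{m+e}(Z')=h^{-1} \Sg_m(Z)$.

(3) If $p>0$ and $h: Z' \to Z$ is a universal homeomorphism of schemes locally of finite type over $k$, then $\Sg_m(Z')=h^{-1} \Sg_m(Z)$.
\end{cor}

Proof. (1) Let $Z \subset A_1$ be a second embedding. The diagonal $Z \to Z \times A_1$ is a section of a smooth morphism, so it is locally cut out by $\dim A_1$ functions. Lift them to an open subset of $A \times A_1$. Lemma \ref{ci}, with $r=t=\dim A_1$, gives $\Sg_m(Z, A \times A_1)=\Sg_m(Z, A)$. By symmetry, this also equals $\Sg_m(Z, A_1)$.

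(2) Locally, $Z'$ is cut out by $t$ functions in an open subset of $Z \times \Af^{e+t}$ for some $t$. Lift the functions and apply Lemma \ref{ci}.

(3) We may assume that $Z$ and $Z'$ are affine. Choose generators $u_1, \ldots, u_r$ of $\co(Z')$ over $\co(Z)$. There is a power $q$ of $p$ such that each $u_i^q$ is the image of some $a_i \in \co(Z)$. The subscheme $\{u_i^q=a_i \text{ for all } i\}$ of $Z \times \Af^r$ contains $Z'$ and maps bijectively to $Z$, so it equals $Z'$ as a set. Apply Lemma \ref{ci} with $t=r$. \qed

\subsection{}\label{space} By a {\it space} we mean a scheme that is locally of finite type over $k$, or (if $p>0$) locally the perfection of such a scheme. Two reduced finitely generated models of a perfect $k$-algebra are contained in a third. So by Corollary \ref{intr} (3), the set $\Sg_m(Z)$ is defined for every space $Z$.

We also need a constructible analog. Let $\pt$ and $\pH$ denote truncation and cohomology for the middle perversity \cite{BBD}. Let $\Sg^\ell_m(Z)$ be the set of points of $Z$ at which the stalk of $\pt_{<m} \FF_\ell$ is nonzero. This set depends only on the \'etale site, and it is compatible with \'etale pullback.

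\begin{lem}\label{crit}
Let $Z$ be a nonempty space. Suppose that for every $m$, each of the sets $\Sg_m(Z)$ and $\Sg^\ell_m(Z)$ is either empty or equal to $Z$. Then $Z$ is of some pure dimension $d$ and satisfies (1), (2) and (3) of Theorem \ref{main}.
\end{lem}

Proof. Let $\eta$ be the generic point of an irreducible component of dimension $e$. We first show that

(a) Each of the sets $\Sg_m(Z)$ and $\Sg^\ell_m(Z)$ contains $\eta$ if and only if $e<m$.

Near $\eta$, we may assume that $Z$ is smooth and is closed in a smooth scheme $A$ of dimension $n$. Then $R \G_Z \co_A$ is concentrated in degree $n-e$, and its support is $Z$ by $\S$\ref{supp} (c). Moreover $\FF_\ell$ is concentrated in perverse degree $e$. This proves (a).

Let $d$ be the dimension of any component. By (a) and the hypothesis, $\Sg_d(Z)=\Sg^\ell_d(Z)=\emptyset$. By (a) again, every component has dimension at least $d$. Since the first component was arbitrary, $Z$ is of pure dimension $d$.

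The remaining statements are local. So let $Z$ be of finite type and closed in a smooth scheme $A$ of pure dimension $n$. By $\S$\ref{supp} (a), $\ch^j_Z(\co_A)=0$ for $j>n-d$. The vanishing for $j<n-d$ holds because $A$ is Cohen-Macaulay. This proves (1).

Similarly $\pt_{<d} \FF_\ell=0$. As $\FF_\ell$ always lies in perverse degrees at most $\dim Z$, we get (3).

For (2), let $R=Q/J$ be a local ring of $Z$, where $Q$ is the corresponding local ring of $A$. By a theorem of Lyubeznik \cite[Theorem 1.1]{Ly}, $H^{\dim Q-i}_J(Q)=0$ if and only if the Frobenius acts nilpotently on $H^i_\fm(R)$. Since $\dim Q-\dim R=n-d$, this is the case for all $i<\dim R$. Then $H^i_\fm(R_\perf)$, which is the direct limit of $H^i_\fm(R)$ along the Frobenius, is zero. \qed

\section{Hypersurfaces in $\PP^1$-bundles}

\subsection{} We call a morphism of spaces $\pi: Z \to Y$ {\it binary} if, \'etale locally on $Y$, the $Y$-scheme $Z$ is the zero locus in $Y \times \PP^1$ of a homogeneous form in two variables with coefficients in $\co(Y)$. The identification is only required up to nilpotents, or up to perfection in the case of perfect spaces. The form may vanish identically on some fibers, or on all of them, and nothing is assumed about the singularities of $Y$.

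\begin{prop}\label{key}
Let $\pi: Z \to Y$ be binary. Then for every $m$, the sets $\Sg_m(Z)$ and $\Sg^\ell_m(Z)$ are unions of fibers of $\pi$.
\end{prop}

Both sets are compatible with \'etale pullback. If $Y' \to Y$ is \'etale and $y' \mapsto y$, then the fiber of $Z \times_Y Y'$ over $y'$ surjects onto the fiber of $Z$ over $y$. So the statement is \'etale local on $Y$. In the perfect case, we pass to a model of $Y$ on which the coefficients of the form are defined. Thus we may assume that $Y$ is a closed subscheme of $A=\Af^n$ and that $Z \subset Y \times \PP^1$ is the zero locus of a form.

Lift the coefficients of this form to $A$. Let $A_0 \subset A$ be their common zero set and $D \subset A \times \PP^1$ the zero set of the lifted form. Let $f: A \times \PP^1 \to A$ be the projection. Then $Z=D \cap f^{-1}(Y)$. The fiber of $D$ over a point $a$ is $\PP^1$ if $a \in A_0$ and is finite otherwise.

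\subsection{} We first prove the proposition for $\Sg_m(Z)$. Set $\Phi=R \G_D f^*$. For a quasi-coherent sheaf $M$ on $A$, we have

(a) $\Phi(M)$ lies in degrees $0$ and $1$.

(b) If $\G_{A_0} M=M$, then $\Phi(M)$ lies in degree $0$.

(c) If $\G_{A_0} M=0$, then $\Phi(M)$ lies in degree $1$.

Here (a) holds because $D$ is locally defined by one equation, and (b) holds because $f^{-1}(A_0) \subset D$. In (c), no associated point of $M$ lies in $A_0$. By \cite[Theorem 23.2]{Ma}, the associated points of $f^* M$ are the generic points of the fibers of $f$ over the associated points of $M$. None of them lies in $D$. So $\G_D f^* M=0$, and (c) follows from (a).

Let $K=R \G_Y \co_A$, so that $\Phi(K)=R \G_Z \co_{A \times \PP^1}$. Put $j=n+1-m$, $M=\ch^j(K)$ and $M_0=\G_{A_0} M$. Let $K''$ be the cone of the natural map $M_0[-j] \to \tau_{\ge j} K$, and complete $K \to K''$ to a distinguished triangle
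$$K' \to K \to K'' \to K'[1].$$
Then $K'$ lies in degrees $\le j$ and $\ch^j(K')=M_0$. By (a) and (b), $\Phi(K')$ lies in degrees $\le j$. On the other hand, $K''$ lies in degrees $\ge j$ and $\ch^j(K'')=M/M_0$. Since $\G_{A_0}(M/M_0)=0$, (a) and (c) show that $\Phi(K'')$ lies in degrees $>j$. Therefore
$$\tau_{>j} R \G_Z \co_{A \times \PP^1} \cong \Phi(K'').$$
The cohomology of $K''$ vanishes outside $Y$. By $\S$\ref{supp} (b) and (c),
$$\Sg_m(Z)=D \cap f^{-1}(\supp K'')=\pi^{-1}(\supp K'').$$

\subsection{} We now treat $\Sg^\ell_m(Z)$. Let $Y_0=Y \cap A_0$. For a perverse $\FF_\ell$-sheaf $M$ on $Y$, we have

(a) $\pi^* M$ lies in perverse degrees $0$ and $1$.

(b) If $M$ is supported on $Y_0$, then $\pi^* M$ lies in perverse degree $1$.

(c) If $M$ has no nonzero quotient supported on $Y_0$, then $\pi^* M$ lies in perverse degree $0$.

Indeed, the pullback of $M$ to $Y \times \PP^1$ lies in perverse degree $1$ \cite[4.2.4]{BBD}. In case (b) it is supported on $Z$, which proves (b). The inclusion of the complement of $Z$ in $Y \times \PP^1$ is an affine morphism, so restriction to $Z$ has perverse amplitude $[-1, 0]$ \cite[4.1.10]{BBD}. This proves (a).

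For (c), let $N=\pH^1(\pi^* M)$. The fibers of $\pi$ have dimension at most one, so $R \pi_* N$ lies in perverse degrees $\ge -1$ \cite[4.2.4]{BBD}. Over $Y \setminus Y_0$ the map $\pi$ is finite, so $\pH^{-1}(R \pi_* N)$ is supported on $Y_0$. Hence
\begin{align*}
\Hom(N, N) &=\Hom(\pi^* M, N[-1])=\Hom(M, R \pi_* N[-1]) \\ &=\Hom(M, \pH^{-1}(R \pi_* N))=0.
\end{align*}
Thus $N=0$ and (c) is proved.

Let $K$ be the constant sheaf $\FF_\ell$ on $Y$. Put $j=m-1$ and $M=\pH^j(K)$, and let $M_0$ be the largest quotient of $M$ supported on $Y_0$. The kernel $M'$ of $M \to M_0$ has no nonzero quotient supported on $Y_0$. Define $K'$ and $K''$ by distinguished triangles
$$K' \to \pt_{\le j} K \to M_0[-j] \to K'[1], \qquad K' \to K \to K'' \to K'[1].$$
Then $K'$ lies in perverse degrees $\le j$ and $\pH^j(K')=M'$. By (a) and (c), $\pi^* K'$ lies in perverse degrees $\le j$. Similarly $K''$ lies in perverse degrees $\ge j$ and $\pH^j(K'')=M_0$. By (a) and (b), $\pi^* K''$ lies in perverse degrees $>j$. Therefore $\pt_{<m} \FF_\ell \cong \pi^* K'$ on $Z$. So $\Sg^\ell_m(Z)$ is the inverse image of the set of points at which $K'$ has nonzero stalk. This completes the proof of Proposition \ref{key}. \qed

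\section{Proof of the main theorem}

\subsection{}\label{bin} Let $s \in S$. In case (i) of $\S$\ref{setup}, put $V_s=P_s$. In case (ii), put $V_s=V^+ \oplus \bigoplus_{c<0} V_{c \a_s}$. This is the sum of the weight spaces on which $\lambda$ is nonnegative, where $\lambda$ is a dominant coweight orthogonal to $\a_s$ and to no other simple root. In both cases $V_s$ is stable under $P_s$. Set
$$Y_s=\{g P_s \in G/P_s;\ g^{-1} \cdot x \in V_s\}.$$
The projection $G/B \to G/P_s$ restricts to $\pi_s: \cb_x \to Y_s$. We show that

(a) $\pi_s: \cb_x \to Y_s$ is binary.

Let $U \subset Y_s$ be an open subset over which $G \to G/P_s$ has a section $\sigma$, and let $y=\sigma^{-1} \cdot x: U \to V_s$. Then $\pi_s^{-1}(U)$ is the set of $(u, h B) \in U \times P_s/B$ with $h^{-1} \cdot y(u) \in V^+$. We identify $P_s/B$ with $\PP^1$.

In case (i), the condition says that $y(u)$ fixes $h B$. The group $P_s$ acts on $\PP^1$ through $PGL_2$. After shrinking $U$, the image of $y$ lifts to $\tilde y: U \to GL_2$. The condition is then the vanishing of the quadratic form $v \mapsto v \wedge \tilde y v$.

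In case (ii), $V_s/V^+$ is a $B$-module of dimension at most one. If it is zero, we take the zero form. Otherwise it defines a line bundle on $P_s/B$, and the class of $h^{-1} \cdot y(u)$ modulo $V^+$ is a section of its pullback to $U \times \PP^1$. Such a section is a homogeneous form with coefficients in $\co(U)$. This proves (a).

\subsection{}\label{tits} The next statement is Tits' connectedness argument, in the form that we need.

(a) If a subset of $\cb_x$ is a union of fibers of $\pi_s$ for every $s \in S$, then it is empty or equal to $\cb_x$.

Let $z$ and $z'$ be points of the scheme $\cb_x$. They are the images of two points with values in some algebraically closed field $k' \supset k$. By the Bruhat decomposition, we may write these as $g B$ and $g \dot w B$, with $g \in G(k')$ and $w \in W$. Then $g^{-1} \cdot x \in V^+ \cap \dot w \cdot V^+$.

Choose a reduced expression $w=s_1 \cdots s_l$ and put $w_i=s_1 \cdots s_i$. If a root $\a$ satisfies $\a>0$ and $w^{-1} \a>0$, then $w_i^{-1} \a>0$ for all $i$. In case (i), the group $V^+ \cap \dot w \cdot V^+$ is generated by $T$ and the root subgroups of such roots $\a$. In case (ii), this intersection is the sum of $V_0$ and the $V_{c \a}$ for such $\a$ and $c>0$. In both cases
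$$V^+ \cap \dot w \cdot V^+ \subset \dot w_i \cdot V^+.$$
So all the points $g \dot w_i B$ lie in $\cb_x(k')$. Moreover $g \dot w_{i-1} B$ and $g \dot w_i B$ have the same image under $\pi_{s_i}$. Hence a subset as in (a) that contains $z$ also contains $z'$. This proves (a).

\subsection{} By $\S$\ref{bin} (a) and Proposition \ref{key}, the sets $\Sg_m(\cb_x)$ and $\Sg^\ell_m(\cb_x)$ are unions of fibers of $\pi_s$ for every $s$. By $\S$\ref{tits} (a), each of them is empty or equal to $\cb_x$. Theorem \ref{main} now follows from Lemma \ref{crit}. \qed

\subsection{} We prove Corollary \ref{cons}. Write $R=Q/J$, where $Q$ is a local ring of $G/B$, and let $c$ be the codimension of $\cb_x$ in $G/B$. By Theorem \ref{main}, $H^j_J(Q)=0$ for $j \neq c$.

(1) This is the usual Mayer-Vietoris argument. The vanishing persists after completion, so we replace $Q$ by $\hat Q$. All minimal primes of $J$ have height $c$. If the statement fails, then $\sqrt J=J_1 \cap J_2$, where $J_1$ and $J_2$ are intersections of nonempty sets of minimal primes of $J$ and $J_1+J_2$ has height at least $c+2$. Let $\mathfrak q$ be a minimal prime of $J_1+J_2$, of height $h \ge c+2$. We have the exact sequence
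$$H^{h-1}_J(Q_{\mathfrak q}) \to H^h_{\mathfrak q}(Q_{\mathfrak q}) \to H^h_{J_1}(Q_{\mathfrak q}) \oplus H^h_{J_2}(Q_{\mathfrak q}).$$
The first term is zero since $h-1>c$. By the Hartshorne-Lichtenbaum theorem \cite{Ha}, a regular local ring of dimension $h$ has no local cohomology in degree $h$ with respect to an ideal of height less than $h$. So the last term is zero. But the middle term is nonzero, a contradiction.

(2) If $p>0$, we saw in the proof of Lemma \ref{crit} that the Frobenius is nilpotent on $H^i_\fm(R)$ for $i<\dim R$. If it is also injective, these groups vanish. If $k=\CC$ and $R$ is Du Bois, then $\Ext^j_Q(R, Q) \to H^j_J(Q)$ is injective for all $j$, by a theorem of Ma, Schwede and Shimomoto \cite{MSS}. So $\Ext^j_Q(R, Q)=0$ for $j \neq c$, and $R$ is Cohen-Macaulay.

(3) Let $U=\cb_x \setminus H$. Since $U$ is affine and $\FF_\ell[d]$ is perverse, Artin's vanishing theorem \cite[4.1.2]{BBD} gives $H^i_c(U, \FF_\ell)=0$ for $i<d$. The long exact sequence of the pair $(\cb_x, H)$ gives the claim. If $k=\CC$, the finitely generated group $H^i_c(U, \ZZ)$, $i<d$, is then divisible by every prime, hence zero.

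(4) Let $G=GL_n$ and $V=\Lie G$, and let $C$ be the orbit of a nilpotent matrix $x$. The variety in question is $C \cap V^+$. Let $X=\{g \in G;\ g^{-1} \cdot x \in V^+\}$, with its reduced structure. The map $X \to \cb_x$ is a $B$-torsor. The map $X \to C \cap V^+$ is a base change of the orbit map $G \to C$, which is smooth and surjective for $GL_n$. By Corollary \ref{intr} (2), $C \cap V^+$ is of some pure dimension $e$ and $\Sg_e(C \cap V^+)=\emptyset$. As in the proof of Lemma \ref{crit}, it is a cohomological complete intersection. \qed

\subsection{} Finally we prove Theorem \ref{aff}. Let $V^+$ be $I$ or $\Lie I$, according to the nature of $\g$. For a simple affine reflection $s$, let $P_s \supset I$ now be the corresponding parahoric subgroup, and let $V_s$ be $P_s$ or $\Lie P_s$. Define $Y_s \subset LG/P_s$ and $\pi_s: \Fl_\g \to Y_s$ as in $\S$\ref{bin}.

Fix $y \in Y_s$. The fiber $\pi_s^{-1}(y)$ is quasi-compact and $\Fl_\g$ is locally bounded. So there is a finite union $X$ of Schubert varieties in $LG/P_s$ such that $\pi_s^{-1}(X \cap Y_s)$ is a neighborhood of $\pi_s^{-1}(y)$ in $\Fl_\g$.

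The map $LG \to LG/P_s$ has sections \'etale locally. The reductive quotient of $P_s$ has semisimple rank one, and $V^+$ is the inverse image in $V_s$ of a Borel subgroup or Borel subalgebra of this quotient. Applying the computation of $\S$\ref{bin} to the reductive quotient, we see that $\pi_s$ is binary over $X \cap Y_s$. By Proposition \ref{key}, each of $\Sg_m(\Fl_\g)$ and $\Sg^\ell_m(\Fl_\g)$ either contains $\pi_s^{-1}(y)$ or is disjoint from it.

Two $k'$-points in the same connected component of $\Fl$ can be written as $g I$ and $g \dot w I$, with $w$ in the affine Weyl group. The argument of $\S$\ref{tits} applies, with affine roots in place of roots and with the integral points of $T$ or $\Lie T$ in place of $T$ or $V_0$. Hence Lemma \ref{crit} applies to the intersection of $\Fl_\g$ with each connected component of $\Fl$. Right multiplication by the normalizer of $I$ preserves $\Fl_\g$ and permutes these intersections transitively. So they all have the same dimension, and the theorem follows. \qed

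\end{document}
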